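\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\app}{\phi_{\rm app}}

\title{Validity of Whitham's modulation equations for nonlinear Klein--Gordon systems via a modulated stress-energy method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Whitham's modulation equations govern the slow evolution of subluminal wave trains of nonlinear Klein--Gordon systems, provided that the waves are spectrally stable in a nondegenerate sense. The waves may have large amplitude and several phases, the dimension is arbitrary, and the description holds for as long as the modulation stays smooth. No integrability, analyticity or continuous symmetry of the potential is used. For scalar equations with a periodic potential, such as sine-Gordon, all kink trains satisfy the stability condition, and the result extends to arbitrary perturbations of finite energy. The proof contracts a modulated stress-energy tensor with a timelike vector field that follows the wave crests.
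\end{abstract}

\tableofcontents

\section{Introduction}

We study the nonlinear Klein--Gordon system
\begin{equation}\label{KG}
\e^2\Box\phi=V'(\phi),\qquad \phi:\R^{1+d}\to\R^m,
\end{equation}
for the Minkowski metric $g=\mathrm{diag}(-1,1,\dots,1)$. Here $d\ge1$, $V:\R^m\to\R$ is smooth with gradient $V'$, and $\e$ is small. We are concerned with periodic waves of amplitude $O(1)$ and wavelength $O(\e)$. Whitham \cite{W65,W74} predicted that if the wave vectors vary on the scale $1$, then the solution keeps the form $\Phi(G,\theta/\e)$, with $\Phi$ a periodic profile, and the phases $\theta=(\theta^1,\dots,\theta^N)$ solve the averaged system
\begin{equation}\label{W}
\partial_\mu\big(A_{ab}(G)\,\partial^\mu\theta^b\big)=0,\qquad G^{ab}=\partial^\mu\theta^a\partial_\mu\theta^b .
\end{equation}
The matrix $A$ is defined in \eqref{AF}. The scalar case of \eqref{KG} is the standard example of this theory, and its formal expansions are classical \cite{Luke,AB}. The problem is to show that exact solutions follow \eqref{W} for times of order $1$, that is, over $O(1/\e)$ periods. A direct energy estimate loses a factor $e^{Ct/\e}$.

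For conservative equations, we know of two settings where modulation theory has been justified. The first is that of integrable equations in one space dimension, with data suited to inverse scattering. See \cite{LL,DVZ} for KdV and \cite{BM} for sine-Gordon. The second is that of harmonic waves $ae^{i\theta/\e}$, which are orbits of a symmetry of the equation, so that the fast phase can be factored out. See \cite{Gr,DS,BKS,BKZ} for Schr\"odinger equations and \cite{Salvi} for the complex Klein--Gordon equation. For general Hamiltonian wave trains, \cite{BNR} relates the hyperbolicity of the modulation system to spectral stability, and \cite{Leb} shows that strongly nonlinear expansions can be destroyed by instabilities. The nonlinear theories of \cite{DSSS,JNRZ} rely on dissipation. To our knowledge, validity in Sobolev spaces has remained open for anharmonic wave trains of non-integrable conservative equations. We prove it for the subluminal wave trains of \eqref{KG}.

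Our starting point is an idea of Salvi \cite{Salvi}, who derived the relativistic Euler equations from the complex Klein--Gordon equation by a variant of the modulated energy method of \cite{Br}. He modulates the whole stress-energy tensor and contracts it with the four-velocity of the limiting fluid. In our problem the four-velocity is replaced by a vector field tangent to the wave crests.

\subsection{Context on wave trains}

Fix $1\le N\le d$ and vectors $\ell_1,\dots,\ell_N\in\R^m$, possibly zero, such that $V(\cdot+\ell_a)=V$. A \emph{profile} is a smooth map $\Phi:\R^N\to\R^m$ with
\begin{equation}\label{cell}
G^{ab}\partial_a\partial_b\Phi=V'(\Phi),\qquad \Phi(\vartheta+2\pi e_a)=\Phi(\vartheta)+\ell_a,
\end{equation}
where $\partial_a=\partial/\partial\vartheta^a$. If $\theta$ is linear with Gram matrix $G$, then $\Phi(\theta/\e)$ solves \eqref{KG}. This wave train is \emph{subluminal} if $G$ is positive definite. It is then static in some inertial frame, and it is spectrally stable exactly when all the Bloch operators
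\[
L_\eta=-G^{ab}(\partial_a+i\eta_a)(\partial_b+i\eta_b)+V''(\Phi)\quad\text{on }L^2(\T^N;\mathbb C^m),\qquad \T^N=(\R/2\pi\mathbb Z)^N,
\]
are nonnegative. We write $L=L_0$ and $Z_a=\partial_a\Phi$, so that $LZ_a=0$. We denote by $Z$ the $m\times N$ matrix with columns $Z_a$, and by $\av\cdot$ the mean over $\T^N$.

\begin{defi}\label{stable}
A \emph{stable family} is a family of profiles $\Phi(G,\cdot)$, smooth in $(G,\vartheta)$ for $G$ in an open set $\mathcal O$ of positive definite matrices, such that
\begin{enumerate}[label=(S\arabic*)]
\item $Z_1,\dots,Z_N$ form a basis of $\ker L$;
\item $L_\eta\ge c|\eta|^2$ for all $\eta\in[-\frac12,\frac12]^N$, with $c>0$ locally uniform in $G$.
\end{enumerate}
\end{defi}

The coefficients of \eqref{W} and the averaged Lagrangian are
\begin{equation}\label{AF}
A_{ab}(G)=\av{Z_a\cdot Z_b},\qquad F(G)=\tfrac12G^{ab}A_{ab}(G)+\av{V(\Phi)}.
\end{equation}

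The basic example is $m=N=1$, with $V$ $2\pi$-periodic and $\min V=0$. For $G=k^2$ with $k>0$, the \emph{kink train} is defined by
\begin{equation}\label{kink}
k\,\partial_\vartheta\Phi=\sqrt{2(V(\Phi)+\lambda(k))},\qquad \Phi|_{\vartheta=0}=0,\qquad
\frac1{2\pi}\int_0^{2\pi}\frac{ds}{\sqrt{2(V(s)+\lambda(k))}}=\frac1k .
\end{equation}
The last integral decreases from $+\infty$ to $0$ as $\lambda$ runs through $(0,\infty)$, so it determines a smooth function $\lambda(k)>0$. Kink trains form a stable family with $\ell_1=2\pi$ and $\mathcal O=(0,\infty)$. This is proved in Proposition \ref{examples}, which also gives coupled examples with several phases.

\subsection{WKB approximation}

Let $\theta$ be a smooth phase with $G\in\mathcal O$, and put $K^a_\mu=\partial_\mu\theta^a$. Differentiating $\Psi(x,\theta(x)/\e)$ amounts to applying $\D_\mu=\partial_\mu+\e^{-1}K_\mu^a\partial_a$ to $\Psi(x,\vartheta)$. These operators commute, and
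\begin{equation}\label{twoscale}
\e^2\D^\mu\D_\mu=G^{ab}\partial_a\partial_b+\e\mathcal T+\e^2\Box,\qquad \mathcal T=2K^{a\mu}\partial_\mu\partial_a+(\Box\theta^a)\partial_a .
\end{equation}
For $\Psi=\Phi(G,\vartheta)+\e\Psi_1$, the terms of order $\e$ in \eqref{KG} give $L\Psi_1=\mathcal T\Phi$. The solvability condition for this equation is \eqref{W}, by the following classical computation.

\begin{prop}\label{solv}
We have $\av{Z_a\cdot\mathcal T\Phi}=\partial_\mu(A_{ab}K^{b\mu})$.
\end{prop}
\begin{proof}
The difference of the two sides is $K^{b\mu}\av{Z_a\cdot\partial_\mu Z_b-Z_b\cdot\partial_\mu Z_a}$. Since $\partial_\mu\Phi$ is periodic, $\av{Z_a\cdot\partial_\mu Z_b}=-\av{\partial_a\partial_b\Phi\cdot\partial_\mu\Phi}$, which is symmetric in $a$ and $b$.
\end{proof}

\subsection{Main results}

Let $\mathcal X=C^\infty([0,T];H^\infty(\R^d))$, where $H^\infty=\bigcap_sH^s$.

\begin{defi}
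A smooth solution $\theta$ of \eqref{W} is \emph{regular on $[0,T]$} if $\partial\theta$ is bounded, $\partial^2\theta\in\mathcal X$, and $G$ takes its values in a compact subset of $\mathcal O$.
\end{defi}

No smallness is required of $T$ or of $\partial^2\theta$. The stress-energy tensors of \eqref{KG} and \eqref{W} are
\[
\mathbf T^\e_{\mu\nu}=\e^2\partial_\mu\phi\cdot\partial_\nu\phi-g_{\mu\nu}\Big(\frac{\e^2}2\partial^\alpha\phi\cdot\partial_\alpha\phi+V(\phi)\Big),\qquad
\mathbf T_{\mu\nu}=A_{ab}K^a_\mu K^b_\nu-g_{\mu\nu}F(G).
\]

\begin{thm}\label{T1}
Let $\Phi$ be a stable family and let $\theta$ be a regular solution of \eqref{W} on $[0,T]$. Let $s=\lfloor d/2\rfloor+1$ and let $p\ge d+5$ be an integer. There are constants $\e_0,C>0$, a phase shift $\theta_1\in\mathcal X$ with $\theta_1|_{t=0}=0$, and smooth functions $\app^\e$, $0<\e\le\e_0$, with the following properties.
\begin{enumerate}[label=\roman*)]
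\item We have $|\app^\e-\Phi(G,\theta/\e+\theta_1)|\le C\e$ on $[0,T]\times\R^d$.
\item If the initial data satisfy
\[
\|(\phi^\e-\app^\e)(0)\|_{H^s}+\|\partial_t(\phi^\e-\app^\e)(0)\|_{H^{s-1}}\le\e^p,
\]
then the solution $\phi^\e$ of \eqref{KG} exists on $[0,T]$, and for all $t\in[0,T]$
\[
\|(\phi^\e-\app^\e)(t)\|_{L^\infty}+\e\|\partial(\phi^\e-\app^\e)(t)\|_{L^2}\le C\e^{p-d-2}.
\]
\item For these solutions $|\phi^\e-\Phi(G,\theta/\e+\theta_1)|\le C\e$, and $\mathbf T^\e(t)\to\mathbf T(t)$ in distributions for every $t\in[0,T]$.
\end{enumerate}
\end{thm}

For scalar equations we need neither a spectral hypothesis nor higher-order preparation of the data.

\begin{thm}\label{T2}
Let $m=N=1$, let $V$ be smooth and $2\pi$-periodic with $\min V=0$, and let $\Phi$ be the family \eqref{kink}. Let $\theta$ be a regular solution of \eqref{W} on $[0,T]$, and put $k=\sqrt G$. Let $\phi^\e$ be any solution of \eqref{KG} such that $w=\phi^\e-\Phi(G,\theta/\e)$ satisfies $(w,\partial_tw)(0)\in H^1\times L^2$. Define
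\[
H_0^\e(t)=\frac12\int_{\R^d}\Big|\e\,\partial\phi^\e-\sqrt{2(V(\phi^\e)+\lambda(k))}\;\frac{\partial\theta}k\Big|^2dx .
\]
There are $\e_0,C>0$, depending only on $V$, $\theta$ and $T$, such that the following holds.
\begin{enumerate}[label=\roman*)]
\item For $\e\le\e_0$ and $t\in[0,T]$, we have $H_0^\e(t)\le C\,(H_0^\e(0)+\e^2)$.
\item If $H_0^\e(0)\to0$ and $\e\phi^\e(0)\to\theta(0)$ in $L^2_{\rm loc}$, then $\e\phi^\e\to\theta$ in $L^\infty([0,T];L^2_{\rm loc})$, and $\mathbf T^\e(t)\to\mathbf T(t)$ in distributions for every $t\in[0,T]$.
\end{enumerate}
\end{thm}

The Cauchy data of the uncorrected ansatz $\Phi(G,\theta/\e)$ satisfy the hypotheses of ii), with $H_0^\e(0)=O(\e^2)$.

\subsection{Comments}

The stability hypothesis is necessary up to borderline cases. If some $L_\eta$ has a negative eigenvalue, then Theorem \ref{T1} ii) fails for every $p$, even for a linear phase (Appendix \ref{app}). For sine-Gordon, kink trains are the only spectrally stable periodic travelling waves \cite{JMMP}. So Theorem \ref{T2} covers all the stable single-phase waves of that equation. It does so in every dimension, and it applies equally to non-integrable potentials.

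We do not treat superluminal waves, waves that are stable but violate (S1) or (S2), or times beyond the formation of singularities in \eqref{W}. For systems, the data must be prepared to a high finite order.

Several ingredients besides \cite{Salvi} come from earlier work. Energy estimates in a frame that follows a single interface appear in \cite{J,dPJM}. The two-scale expansion is that of \cite{Luke}. Combining a high-order expansion with Bloch stability is the strategy used for the dynamic Cauchy--Born rule in \cite{EM}; see also \cite{OT}. The matrices $B_c$ below are the flux correctors of periodic homogenization \cite{JKO}. The change of unknown in Section \ref{s7} is an approximate field of extremals in the sense of Weierstrass and Hilbert \cite{GH}.

\subsection{Idea of the proof}

The difference $w=\phi-\app$ solves $\Box w=\e^{-2}V''(\app)w$, up to small errors. Two difficulties arise. The potential has size $\e^{-2}$ and need not have a sign, and its time derivative is larger by a further factor $\e^{-1}$.

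To treat the first, we write $w=Y\sigma+v$. The columns of $Y$ are the derivatives of $\app$ with respect to the phases, so $\sigma$ is a phase error. The linearized equation then derives from a Lagrangian that is a quadratic form with bounded coefficients in $(\partial\sigma,\partial v,v/\e)$. Its stress-energy tensor $h$ is our modulated stress-energy tensor.

To treat the second, we contract $h$ with a timelike vector field $U$ such that $U\theta=0$. Such a field exists because the waves are subluminal. Derivatives along $U$ do not see the fast variable $\theta/\e$. We prove two properties of $\cH=\int h_{0\nu}U^\nu dx$.
\begin{enumerate}[label=\arabic*)]
\item The \textbf{coercivity property}: for a suitable splitting of $w$, $\cH$ controls $(\partial\sigma,\partial v,v/\e)$ in $L^2$, up to $\|w\|_{L^2}$. This comes from (S1) and (S2).
\item The \textbf{propagation property}: $\cH$ satisfies a Gronwall inequality with constants independent of $\e$.
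\end{enumerate}
In the scalar case the splitting can be made nonlinear, with $v=0$. This gives Theorem \ref{T2}.

\subsection{Outline of the paper}
\begin{itemize}
\item Sections \ref{s2} and \ref{s3} contain the notations and the facts we need about wave trains.
\item Section \ref{s4} studies the Whitham system and constructs $\app$.
\item Section \ref{s5} defines the modulated energy.
\item Sections \ref{s6} and \ref{s7} prove Theorems \ref{T1} and \ref{T2}.
\item Appendix \ref{app} treats unstable waves.
\end{itemize}

\section{Notations}\label{s2}

The indices $\mu,\nu,\alpha$ run from $0$ to $d$ and are raised with $g$. The indices $i,j$ are spatial, and $a,b,c,e$ label the phases. We write $\partial$ for the spacetime gradient, $\nabla$ for the space gradient, $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the norm of $L^2(\R^d)$ at a fixed time. Constants may depend on $V$, $\Phi$, $\theta$, $T$ and $p$, but never on $\e$.

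A \emph{symbol} is a smooth function $a(\e,x,\vartheta)$ on $[0,\e_0]\times([0,T]\times\R^d)\times\T^N$ that is bounded with all its derivatives. We write $a\in\cS$. We write $a\in\cS_2$ if moreover $a$ and each of its derivatives is dominated by a function of $x$ in $L^\infty([0,T];L^2)$. Finally, $a^\e(x)=a(\e,x,\theta(x)/\e)$, so that $\partial_\mu a^\e=(\D_\mu a)^\e$.

\section{Wave trains}\label{s3}

\begin{prop}\label{flux}
Let $\Phi$ be a profile, and put $\Lambda_c=Z^T\partial_cZ-(\partial_cZ)^TZ$. Then
\begin{equation}\label{zero}
\av{Z_a\cdot\partial_bZ_c}=0 .
\end{equation}
There are periodic antisymmetric matrices $B_c$, smooth in $G$ along a smooth family, such that
\begin{equation}\label{B}
G^{ab}\partial_a\partial_bB_c=\Lambda_c,\qquad G^{bc}\partial_bB_c=0 .
\end{equation}
\end{prop}
\begin{proof}
The left side of \eqref{zero} is symmetric in $(b,c)$. By integration by parts it is antisymmetric in $(a,c)$. Hence it vanishes; this uses only the periodicity of $Z$. It follows that $\av{\Lambda_c}=0$, and we let $B_c$ be the solution with mean zero of the first equation in \eqref{B}. Since $LZ=0$ and $V''$ is symmetric, $G^{bc}\partial_b\Lambda_c=0$. So $G^{bc}\partial_bB_c$ is harmonic with mean zero, and it vanishes.
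\end{proof}

\begin{prop}\label{bloch}
Let $\Phi$ belong to a stable family, and write $z=(z',z'')\in\R^N\times\R^{d-N}$. Every $w\in H^1(\R^d;\R^m)$ can be written as $w=Z(z'/\e)\sigma+v$, with $\sigma,v\in H^1$ and
\[
\|\nabla\sigma\|^2+\|\nabla v\|^2+\e^{-2}\|v\|^2\le C\int\Big(G^{ab}\partial_{z^a}w\cdot\partial_{z^b}w+|\nabla_{z''}w|^2+\e^{-2}V''(\Phi(z'/\e))w\cdot w\Big)dz .
\]
The constant is locally uniform in $G$.
\end{prop}
\begin{proof}
By scaling we may take $\e=1$. Use the Bloch--Fourier decomposition $w=\int e^{i\eta\cdot z}w_\eta(z')\,d\eta$, where $\eta=(\eta',\eta'')\in[-\frac12,\frac12]^N\times\R^{d-N}$ and $w_\eta$ is periodic. Up to a constant factor, the right side is $\int q_\eta\,d\eta$, where by (S2)
\[
q_\eta=\av{\bar w_\eta\cdot L_{\eta'}w_\eta}+|\eta''|^2\av{|w_\eta|^2}\ge c|\eta|^2\av{|w_\eta|^2}.
\]
Write $w_\eta=Z\hat\sigma(\eta)+v_\eta$ with $v_\eta\perp\ker L$. Since $L\ge0$, (S1) gives $\av{\bar w_\eta\cdot Lw_\eta}\ge c\|v_\eta\|^2_{H^1(\T^N)}$. In the part of $\av{\bar w_\eta\cdot L_{\eta'}w_\eta}$ that is linear in $\eta'$, the term quadratic in $\hat\sigma$ vanishes by \eqref{zero}. Therefore
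\[
q_\eta\ge c\|v_\eta\|_{H^1}^2-C|\eta|\,\|w_\eta\|_{L^2}\|v_\eta\|_{H^1}.
\]
The two lower bounds give $\|v_\eta\|_{H^1}^2+|\eta|^2(|\hat\sigma|^2+\|v_\eta\|_{L^2}^2)\le Cq_\eta$. Take for $\sigma$ and $v$ the real parts of $\int e^{i\eta\cdot z}\hat\sigma\,d\eta$ and $\int e^{i\eta\cdot z}v_\eta\,d\eta$, and apply Plancherel's identity.
\end{proof}

\begin{prop}\label{examples}
\begin{enumerate}[label=\roman*)]
\item The kink trains \eqref{kink} form a stable family.
\item Let $m=N$ and $\ell_a=2\pi e_a$. Let $V_1$ be any smooth function on $\T^N$, and let $\mathcal O$ be open and relatively compact among the positive definite matrices. For $\kappa$ small, the potential $V=\kappa V_1$ has a stable family on $\mathcal O$.
\end{enumerate}
\end{prop}
\begin{proof}
For any profile, put $\Xi^{ab}=(G^{ae}G^{bc}-G^{be}G^{ac})\partial_eB_c$. By \eqref{B}, $\partial_a\Xi^{ab}=G^{bc}\Lambda_c$. Hence
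\[
-Z^TL(Z\sigma)=\partial_a\big((G^{ab}Z^TZ+\Xi^{ab})\partial_b\sigma\big).
\]
Suppose that $Z$ is everywhere invertible and that the form $G^{ab}Z^TZ+\Xi^{ab}$ is positive definite on $N\times N$ matrices. Then for $w=Z\sigma$ and $\eta\in[-\frac12,\frac12]^N$,
\[
\av{\bar w\cdot L_\eta w}\ge c\av{|(\partial_\vartheta+i\eta)\sigma|^2}\ge c|\eta|^2\av{|\sigma|^2},
\]
which gives (S1) and (S2). In case i), $Z>0$ and $\Xi=0$.

In case ii), the implicit function theorem gives $\Phi=\vartheta+O(\kappa)$ in $C^3$, smooth in $(G,\vartheta)$, such that $\Phi-\vartheta$ is periodic with mean zero and $G^{ab}\partial_a\partial_b\Phi=V'(\Phi)-\av{V'(\Phi)}$. Multiply this equation by $Z_c$ and take the mean. By \eqref{zero} and $\av{Z_c}=e_c$, we get $\av{V'(\Phi)}=0$. So $\Phi$ is a profile, with $Z=I+O(\kappa)$ and $\Xi=O(\kappa)$.
\end{proof}

\section{The Whitham system}\label{s4}

From now on $\Phi$ is a stable family and $\theta$ is a regular solution of \eqref{W} on $[0,T]$.

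\subsection{The comoving frame}

Let $G_{ab}$ be the inverse of $G^{ab}$, and define
\[
\tilde U^\mu=\delta^\mu_0-G_{ab}K_0^bK^{a\mu},\qquad U=\tilde U/\tilde U^0 .
\]
Then $K^a_\mu\tilde U^\mu=0$ and $-g(\tilde U,\tilde U)=\tilde U^0=1+G_{ab}K^a_0K^b_0\ge1$. So $U$ is uniformly timelike, it is bounded with all its derivatives, $U^0=1$, and $U\theta=0$. In particular
\begin{equation}\label{key}
U^\mu\D_\mu a=U^\mu\partial_\mu a=O(1)\qquad\text{for every }a\in\cS .
\end{equation}

The flow of $U$ defines \emph{comoving coordinates} $(t,y)$, in which $U=\partial_t$ and $\theta$ depends only on $y$. The change of coordinates and its inverse have bounded derivatives of every positive order. In these coordinates $g^{00}=-1$. The matrix $g^{ij}$ is uniformly positive definite, because covectors that annihilate $U$ are spacelike.

\subsection{Hyperbolicity}

We use the following classical fact \cite{HKM}. Suppose that the matrices $\mathcal C^{\mu\nu}$ are smooth and bounded with all their derivatives, and that
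\begin{equation}\label{hyp}
(\mathcal C^{\mu\nu})^T=\mathcal C^{\nu\mu},\qquad \mathcal C^{00}\le-c,\qquad \mathcal C^{ij}\zeta_i\zeta_j\ge c|\zeta|^2 .
\end{equation}
Then, for $f\in\mathcal X$, the equation $\partial_\mu(\mathcal C^{\mu\nu}\partial_\nu\tau)=f$ has a unique solution $\tau\in\mathcal X$ with zero Cauchy data.

\begin{prop}\label{linW}
The linearization of \eqref{W} at $\theta$ satisfies \eqref{hyp} in comoving coordinates. It can therefore be solved in $\mathcal X$, with zero Cauchy data, for every source in $\mathcal X$.
\end{prop}
\begin{proof}
Let $\chi$ be the variation of $\Phi$ under a variation $\delta G$. It is periodic, and \eqref{cell} gives
\[
L\chi=\delta G^{ab}\partial_aZ_b,\qquad \delta F=\tfrac12A_{ab}\,\delta G^{ab},\qquad \delta^2F=\delta G^{ab}\av{Z_a\cdot\partial_b\chi}=-\av{\chi\cdot L\chi}.
\]
Thus \eqref{W} is the Euler--Lagrange equation of $K\mapsto F(G(K))$, and the coefficients $\mathcal C^{\mu\nu}$ of its linearization form the Hessian of this function. This gives the symmetry. In comoving coordinates the coefficients are also multiplied by the volume density, which does not affect \eqref{hyp}. For $\delta K=\zeta\otimes\sigma$ we find
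\[
\sigma\cdot\mathcal C^{\mu\nu}\zeta_\mu\zeta_\nu\,\sigma=g(\zeta,\zeta)\av{|Z\sigma|^2}-\av{\chi\cdot L\chi},\qquad L\chi=2g(\zeta,K^b)\,\partial_bZ\sigma .
\]
For $\zeta=dt$, this is at most $-\av{|Z\sigma|^2}\le-c|\sigma|^2$, since $L\ge0$.

Now let $\zeta(U)=0$, and write $\zeta=\eta_aK^a+\zeta^\perp$ with $g(\zeta^\perp,K^a)=0$. Then $\zeta^\perp(U)=0$, so $\zeta^\perp$ is spacelike, and $L\chi=2G^{ab}\eta_a\partial_bZ\sigma$. For $w=Z\sigma+i\rho\chi$ and small real $\rho$,
\[
\av{\bar w\cdot L_{\rho\eta}w}=\rho^2\big(G^{ab}\eta_a\eta_b\av{|Z\sigma|^2}-\av{\chi\cdot L\chi}\big)+O(\rho^3).
\]
By (S2), the bracket is at least $c|\eta|^2|\sigma|^2$. Adding $g(\zeta^\perp,\zeta^\perp)\av{|Z\sigma|^2}$ gives the last condition in \eqref{hyp}.
\end{proof}

The conditions \eqref{hyp} are also those under which \cite{HKM} solves quasilinear systems locally in time. This provides regular solutions of \eqref{W}.

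\subsection{Approximate solutions and averaging}

\begin{prop}\label{approx}
There is $\theta_1\in\mathcal X$ with zero Cauchy data such that, for every $n\ge2$, there are $\e_0>0$ and $\Psi(\e,x,\vartheta)$ with $\Psi-\Phi(G,\vartheta)\in\cS_2$, $\Psi|_{\e=0}=\Phi(G,\vartheta+\theta_1)$, and
\begin{equation}\label{res}
\D^\mu\D_\mu\Psi-\e^{-2}V'(\Psi)=\e^{n-1}r,\qquad r\in\cS_2 .
\end{equation}
\end{prop}
\begin{proof}
First let $\Theta$ be an arbitrary phase whose Gram matrix $G[\Theta]$ lies in $\mathcal O$. Insert $\Psi[\Theta]=\sum_{j=0}^n\e^j\Psi_j$, with $\Psi_0=\Phi(G[\Theta],\vartheta)$, into $\mathcal R=\e^2\D^\mu\D_\mu\Psi-V'(\Psi)$, where $\D$ is built from $\Theta$. By \eqref{twoscale}, the coefficient of $\e^0$ vanishes. For $1\le j\le n$, the coefficient of $\e^j$ is $-L\Psi_j+S_j$. Here $S_j$ is periodic and depends only on $\Theta$ and $\Psi_0,\dots,\Psi_{j-1}$, and $S_1=\mathcal T\Psi_0$. Define successively
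\[
\mathcal W_j[\Theta]=\av{Z^TS_j},\qquad \Psi_j=L^{-1}\big(S_j-ZA^{-1}\mathcal W_j\big)\perp\ker L .
\]
By (S1), the partial inverse $L^{-1}$ exists and depends smoothly on $G$. By induction, $\Psi_j$ and $\mathcal W_j$ are smooth functions of $\vartheta$ and of finitely many derivatives of $\Theta$. They vanish when all derivatives of order at least two vanish. We obtain
\[
\mathcal R=\e ZA^{-1}\sum_{j=1}^n\e^{j-1}\mathcal W_j[\Theta]+O(\e^{n+1}).
\]
By Proposition \ref{solv}, $\mathcal W_1$ is the left side of \eqref{W}.

Now take $\Theta=\theta+\sum_{l=1}^{n-1}\e^l\theta_l$. In $\sum_j\e^{j-1}\mathcal W_j[\Theta]$, the coefficient of $\e^0$ vanishes by \eqref{W}. For $1\le l\le n-1$, the coefficient of $\e^l$ is the linearized operator applied to $\theta_l$, plus an element of $\mathcal X$ determined by $\theta,\theta_1,\dots,\theta_{l-1}$. We cancel it with Proposition \ref{linW}. Finally we set
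\[
\Psi(\e,x,\vartheta)=\Psi[\Theta]\big(x,\vartheta+(\Theta-\theta)/\e\big).
\]
The shift is smooth up to $\e=0$, and it converts the operators $\D$ of $\Theta$ into those of $\theta$. The residual and $\Psi-\Phi(G,\vartheta)$ are smooth functions of $\e$, $\vartheta$ and finitely many derivatives of $\theta$ and of the $\theta_l$. They vanish when $\partial^2\theta$, the $\theta_l$ and their derivatives vanish. So both belong to $\cS_2$, and Taylor's formula in $\e$ gives \eqref{res}.
\end{proof}

We put $\app^\e(x)=\Psi(\e,x,\theta(x)/\e)$, and usually omit the superscript. Theorem \ref{T1} i) follows.

\begin{prop}\label{avg}
Fix $t$. Suppose that $\vartheta^\e\in H^1_{\rm loc}(\R^d;\R^N)$ and $\e\nabla\vartheta^\e\to\nabla\theta$ in $L^2_{\rm loc}$. Then $a(\e,x,\vartheta^\e)\to\av{a(0,x,\cdot)}$ in distributions for every $a\in\cS$. If moreover a function $\phi^\e$ satisfies
\[
\e\partial_\mu\phi^\e-K_\mu^b\partial_b\Psi(\e,x,\vartheta^\e)\to0\quad\text{and}\quad V(\phi^\e)-V(\Psi(\e,x,\vartheta^\e))\to0\quad\text{in }L^2_{\rm loc},
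\]
then $\mathbf T^\e(t)\to\mathbf T(t)$ in distributions.
\end{prop}
\begin{proof}
By Fourier series in $\vartheta$, it suffices to show that $E=e^{il\cdot\vartheta^\e}$ tends weakly to zero for $l\in\mathbb Z^N\setminus\{0\}$. Since $|\nabla(l\cdot\theta)|^2\ge G^{ab}l_al_b>0$, the field $X=\nabla(l\cdot\theta)/|\nabla(l\cdot\theta)|^2$ is smooth. We have
\[
E=-i\e X\cdot\nabla E+E\,X\cdot\nabla\big(l\cdot(\theta-\e\vartheta^\e)\big),
\]
and both terms tend to zero in distributions. For the second claim, apply the first to the symbol
\[
K^a_\mu K^b_\nu\,\partial_a\Psi\cdot\partial_b\Psi-g_{\mu\nu}\big(\tfrac12G^{ab}\partial_a\Psi\cdot\partial_b\Psi+V(\Psi)\big),
\]
whose mean at $\e=0$ is $\mathbf T_{\mu\nu}$.
\end{proof}

\section{Definition of the modulated energy}\label{s5}

Let $M=V''(\app)$. We study the linear equation
\begin{equation}\label{lin}
\Box w-\e^{-2}Mw=f .
\end{equation}
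Let $Y=(\partial_\vartheta\Psi)^\e$, which is an $m\times N$ matrix. Differentiating \eqref{res} in $\vartheta$ shows that
\[
\varrho:=\Box Y-\e^{-2}MY=O(1).
\]
Define the antisymmetric $N\times N$ matrices
\[
\Omega^\mu=Y^T\partial^\mu Y-(\partial^\mu Y)^TY,\qquad
\Xi^{\nu\mu}=(K^{b\nu}K^{c\mu}-K^{b\mu}K^{c\nu})\,(\partial_bB_c)(G,\theta/\e+\theta_1).
\]
Note that $\Xi^{\nu\mu}=-\Xi^{\mu\nu}=(\Xi^{\mu\nu})^T$. By \eqref{B}, both $\Omega^\mu$ and $\partial_\nu\Xi^{\nu\mu}$ are equal to $\e^{-1}K^{c\mu}\Lambda_c(G,\theta/\e+\theta_1)+O(1)$. Hence
\[
\omega^\mu:=\Omega^\mu-\partial_\nu\Xi^{\nu\mu}=O(1).
\]

For a splitting $w=Y\sigma+v$, put $\xi_\mu=Y\partial_\mu\sigma+\partial_\mu v$ and
\begin{equation}\label{Lag}
\cL=\tfrac12\xi^\mu\cdot\xi_\mu+\tfrac12\e^{-2}Mv\cdot v-v\cdot(\partial^\mu Y)\partial_\mu\sigma+\tfrac12\partial_\nu\sigma\cdot\Xi^{\nu\mu}\partial_\mu\sigma .
\end{equation}
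This is a quadratic form in $(\partial\sigma,\partial v,v/\e)$, and each of its coefficients has the form $a^\e$ with $a\in\cS$. Its Euler--Lagrange expressions are
\[
E_v=\partial_\mu\xi^\mu+(\partial^\mu Y)\partial_\mu\sigma-\e^{-2}Mv,\qquad
E_\sigma=\partial_\mu\big(Y^T\xi^\mu-(\partial^\mu Y)^Tv+\Xi^{\mu\nu}\partial_\nu\sigma\big).
\]

\begin{prop}\label{EL}
If $w$ solves \eqref{lin}, then every smooth splitting satisfies
\[
E_v=f-\varrho\sigma,\qquad E_\sigma=Y^T(f-\varrho\sigma)-\varrho^Tv-\omega^\mu\partial_\mu\sigma .
\]
\end{prop}
\begin{proof}
The first identity follows from $\partial_\mu w=\xi_\mu+(\partial_\mu Y)\sigma$. For the second, the symmetry of $M$ gives
\[
Y^Tf-\varrho^Tw=\partial_\mu\big(Y^T\partial^\mu w-(\partial^\mu Y)^Tw\big)=\partial_\mu\big(Y^T\xi^\mu-(\partial^\mu Y)^Tv+\Omega^\mu\sigma\big).
\]
We conclude with $\partial_\mu\Omega^\mu=Y^T\varrho-\varrho^TY$ and $\partial_\mu(\Xi^{\mu\nu}\partial_\nu\sigma)=(\Omega^\nu-\omega^\nu)\partial_\nu\sigma$.
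\end{proof}

We record a special case. For a static wave train with linear phase, we have $\varrho=0$ and $\omega=0$, so $v\cdot E_v+\sigma\cdot E_\sigma=w\cdot f$. For time-independent $\sigma,v\in H^1$, integration by parts and density then give
\begin{equation}\label{static}
2\int\cL\,dx=\int\big(|\nabla w|^2+\e^{-2}Mw\cdot w\big)dx .
\end{equation}

\begin{defi}
With $u=(\sigma,v)$, the \emph{modulated stress-energy tensor} and the \emph{modulated energy} are
\[
h^\mu{}_\nu=\frac{\partial\cL}{\partial(\partial_\mu u)}\cdot\partial_\nu u-\delta^\mu_\nu\cL,\qquad
\cH=-\int_{\R^d}h^0{}_\nu U^\nu\,dx .
\]
\end{defi}

In comoving coordinates, write $\cL=\cL_0+\cL_1+\cL_2$, where $\cL_j$ has degree $j$ in $\partial_tu$. Then $-h^0{}_\nu U^\nu=\cL_0-\cL_2$. Since $g^{00}=-1$ and $\Xi^{00}=0$, we obtain
\begin{equation}\label{H}
2\cH=\int|\xi_0|^2\,dx+q(\sigma,v),\qquad \xi_0=Y\partial_t\sigma+\partial_tv,
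\end{equation}
where $dx$ is the Euclidean volume element and
\begin{equation}\label{q}
q(\sigma,v)=\int\Big(g^{ij}\xi_i\cdot\xi_j+\e^{-2}Mv\cdot v-2v\cdot(\partial^iY)\partial_i\sigma+\partial_i\sigma\cdot\Xi^{ij}\partial_j\sigma\Big)dx .
\end{equation}

\section{Proof of Theorem \ref{T1}}\label{s6}

\subsection{Coercivity property}

In this subsection we use comoving coordinates. The measures $dx$ and $dy$ are comparable, and norms are taken with respect to $dy$. We first choose the splitting.

\begin{prop}\label{gauge}
For $\e$ small and $\tau\in H^1(\R^d;\R^N)$,
\begin{equation}\label{poinc}
\|\tau\|\le C\big(\|Y\tau\|+\e\|\nabla\tau\|\big).
\end{equation}
For $w\in\mathcal X$ and each $t$, the functional $\|\nabla\sigma\|^2+\e^{-2}\|w-Y\sigma\|^2$ has a unique minimizer $\sigma(t)\in H^1$. We have $\sigma\in\mathcal X$ and, with $v=w-Y\sigma$,
\begin{equation}\label{gb}
\|\sigma\|+\|v\|\le C\|w\|,\qquad \|\partial_t\sigma\|\le C\big(\|\partial_tw\|+\|w\|\big).
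\end{equation}
\end{prop}
\begin{proof}
We have $Y^TY=A(G)+a^\e+O(\e)$, where $a\in\cS$ has mean zero. Solve $G^{bc}\partial_b\partial_c\tilde a=a$ on $\T^N$. Since $g^{ij}K_i^bK_j^c=G^{bc}$,
\[
a^\e=\e\,\partial_i\big[(g^{ij}K_j^c\partial_c\tilde a)^\e\big]+O(\e).
\]
By (S1), $A(G)\ge c$. An integration by parts gives
\[
\|Y\tau\|^2\ge c\|\tau\|^2-C\e\|\tau\|\big(\|\nabla\tau\|+\|\tau\|\big),
\]
which proves \eqref{poinc}. Hence $Y^TY-\e^2\Delta$ has an inverse that is bounded on $L^2$ uniformly in $\e$. The minimizer is the solution of
\[
(Y^TY-\e^2\Delta)\sigma=Y^Tw,
\]
and it belongs to $\mathcal X$ by elliptic regularity. This equation gives the first bound in \eqref{gb}. Its time derivative gives the second, because $\partial_tY=O(1)$ by \eqref{key}.
\end{proof}

From now on $(\sigma,v)$ denotes this splitting. We set
\[
\cN(\sigma,v)^2=\|\nabla\sigma\|^2+\|\nabla v\|^2+\e^{-2}\|v\|^2,\qquad
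\cE^2=\|\partial_t\sigma\|^2+\|\partial_tv\|^2+\cN(\sigma,v)^2+\|w\|^2 .
\]

\begin{prop}\label{coer}
There is $C_*>0$ such that, for $\e$ small,
\[
C^{-1}\cE^2\le\cH+C_*\|w\|^2\le C\cE^2 .
\]
\end{prop}
\begin{proof}
The upper bound is clear from \eqref{H} and \eqref{q}. From $\partial_tw=\xi_0+(\partial_tY)\sigma$, $\partial_tv=\xi_0-Y\partial_t\sigma$ and \eqref{gb}, we get
\[
\|\partial_t\sigma\|+\|\partial_tv\|\le C\big(\|\xi_0\|+\|w\|\big).
\]
By \eqref{H}, it remains to prove at a fixed time that
\begin{equation}\label{garding}
c\,\cN^2\le q(\sigma,v)+C\|w\|^2,\qquad \cN=\cN(\sigma,v).
\end{equation}

\emph{Step 1: localization.} Let $\delta>0$ be small and let $\e\le\delta^2$. Constants without a subscript $\delta$ do not depend on $\delta$. Choose smooth functions $\chi_l$ supported in balls $B(y_l,\delta)$ of bounded overlap, with $\sum_l\chi_l^2=1$ and $|\nabla\chi_l|\le C/\delta$. Put $\cN_l=\cN(\chi_l\sigma,\chi_lv)$. Since $\sum_l\chi_l\nabla\chi_l=0$, the terms linear in $\nabla\chi_l$ cancel, and \eqref{gb} gives
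\begin{equation}\label{ims}
\Big|\sum_lq(\chi_l\sigma,\chi_lv)-q(\sigma,v)\Big|+\Big|\sum_l\cN_l^2-\cN^2\Big|\le C_\delta\|w\|^2 .
\end{equation}

\emph{Step 2: frozen coefficients.} On $B(y_l,\delta)$ we use coordinates $z=(z',z'')$ with $z'=\theta(y)$. We take $z''$ linear in $y$ and such that, at $y_l$, the matrix $g^{ij}$ becomes $G\oplus I$. These charts and their inverses have uniformly bounded derivatives.

In such a chart, each coefficient of $q$, viewed as a form in $(\nabla\sigma,\nabla v,v/\e)$, is of the type $a(\e,z,z'/\e)$. Let $q_l$ be obtained by setting $\e=0$ and $z=z(y_l)$ in the first two arguments. This changes the coefficients by $O(\delta)$ on the ball. Up to a constant volume factor, $q_l$ is the form \eqref{q} of the static wave train with profile $\Phi(G(t,y_l),\cdot+\theta_1(t,y_l))$. Let $Y_l$ be the corresponding frozen matrix, so that $|Y-Y_l|\le C\delta$ on the ball.

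Apply \eqref{static} and Proposition \ref{bloch} on $\R^d_z$. They give a second splitting
\[
Y_l\,\chi_l\sigma+\chi_lv=Y_l\sigma_l+v_l,\qquad c\,(\cN_l')^2\le q_l(\chi_l\sigma,\chi_lv),
\]
where $\cN_l'=\cN(\sigma_l,v_l)$ is computed on $\R^d_z$. Define
\[
\mathcal B=q(\sigma,v)+C_1\delta\,\cN^2+C_\delta\|w\|^2 .
\]
By \eqref{ims}, we can choose $C_1$, independent of $\delta$, and $C_\delta$ such that
\begin{equation}\label{calB}
c\sum_l(\cN_l')^2+\delta\sum_l\cN_l^2\le\mathcal B .
\end{equation}

\emph{Step 3: gluing.} Let $\tau_l=\sigma_l-\chi_l\sigma$. Then $Y_l\tau_l=\chi_lv-v_l$, and inequality \eqref{poinc} for the frozen wave train gives
\[
\|\tau_l\|\le C\e\,(\cN_l+\cN_l').
\]
Define $\sigma'=\sum_l\chi_l\sigma_l=\sigma+\sum_l\chi_l\tau_l$ and $v'=w-Y\sigma'$. Then
\[
\nabla\sigma'=\sum_l\big(\chi_l\nabla\sigma_l+\tau_l\otimes\nabla\chi_l\big),\qquad
v'=\sum_l\chi_l\big(v_l+(Y_l-Y)\tau_l\big).
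\]
Since $\e/\delta\le\delta$, the bounded overlap and \eqref{calB} give
\[
\|\nabla\sigma'\|^2+\e^{-2}\|v'\|^2\le C\sum_l\big((\cN_l')^2+\delta^2\cN_l^2\big)\le C\mathcal B .
\]
By minimality, the same bound holds for $(\sigma,v)$.

Finally, $g^{ij}$ is positive definite, so \eqref{q} gives
\[
c\|\nabla v\|^2\le q(\sigma,v)+C\big(\|\nabla\sigma\|^2+\e^{-2}\|v\|^2\big)\le C\mathcal B .
\]
Thus $\cN^2\le C_2\mathcal B$ with $C_2$ independent of $\delta$. Fixing $\delta$ so that $C_1C_2\delta\le\frac12$ proves \eqref{garding}.
\end{proof}

\subsection{Propagation property}

We return to Minkowski coordinates.

\begin{prop}\label{prop}
Let $\e$ be small, $T'\le T$ and $f\in L^1([0,T'];L^2)$. Every solution $w\in C([0,T'];H^1)\cap C^1([0,T'];L^2)$ of \eqref{lin} satisfies
\[
\sup_{t\le T'}\|w(t)\|\le C\Big(\|\partial w(0)\|+\e^{-1}\|w(0)\|+\int_0^{T'}\|f\|\,dt\Big).
\]
\end{prop}
\begin{proof}
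For fixed $\e$, equation \eqref{lin} is well posed in this class. By density we may assume that $w\in\mathcal X$. Noether's identity reads
\[
\partial_\mu(h^\mu{}_\nu U^\nu)=E_\sigma\cdot U\sigma+E_v\cdot Uv+h^\mu{}_\nu\,\partial_\mu U^\nu-\cL_U,
\]
where $\cL_U$ is obtained by applying $U$ to the coefficients of $\cL$. By \eqref{key}, $\cL_U$ is a quadratic form in $(\partial\sigma,\partial v,v/\e)$ with bounded coefficients. The same is true of $h^\mu{}_\nu$. By Proposition \ref{EL} and \eqref{gb},
\[
\|E_\sigma\|+\|E_v\|\le C(\|f\|+\cE).
\]
Integrating in space gives $|\frac{d}{dt}\cH|\le C\cE^2+C\cE\|f\|$. In comoving coordinates we also have $|\frac d{dt}\|w\|^2|\le C\cE^2$, since $\partial_tw=\xi_0+(\partial_tY)\sigma$. Proposition \ref{coer} and Gronwall's lemma yield
\[
\cE(t)\le C\Big(\cE(0)+\int_0^t\|f\|\,dt'\Big).
\]
Comparing the minimizer with $\sigma=0$ gives $\|\nabla\sigma\|\le\e^{-1}\|w\|$. Together with \eqref{gb} and $|\partial Y|\le C/\e$, this shows that $\cE(0)\le C(\|\partial w(0)\|+\e^{-1}\|w(0)\|)$.
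\end{proof}

\subsection{Putting everything together}

Take $n=p+1$ in Proposition \ref{approx}. The function $w=\phi^\e-\app$ solves
\begin{equation}\label{nl}
\Box w=\e^{-2}\big(V'(\app+w)-V'(\app)\big)-\e^pr^\e .
\end{equation}
All derivatives of $V$ are bounded within distance $1$ of the range of $\app$, because this range is bounded modulo the periods $\ell_a$. Since $s>d/2$, equation \eqref{nl} has a unique local solution with $(w,\partial_tw)$ continuous in $H^s\times H^{s-1}$. It continues as long as $\|w\|_{L^\infty}\le1$.

Let $c_0\le1$ be a small constant, and suppose that $\|w\|_{L^\infty}\le c_0\e^2$ on $[0,T']$. Put
\[
\|w\|_j=\sum_{|\beta|\le j}\|(\e\nabla)^\beta w\|,\qquad X_j=\sup_{t\le T'}\|w(t)\|_j .
\]
Then $w$ solves \eqref{lin} with $\|f\|\le Cc_0\|w\|+C\e^p$. For $c_0$ small, Proposition \ref{prop} gives
\[
X_0\le C\e^{p-1}.
\]
Moser's estimate in the variable $x/\e$ gives $\|V'(\app+w)-V'(\app)\|_j\le C\|w\|_j$, and we have $\|r^\e\|_j\le C$. So the usual energy estimate for $\Box$, applied to \eqref{nl}, yields
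\[
\sup_{t\le T'}\|\e\partial w\|_j\le C\e^p+C\e^{-1}X_j\qquad(0\le j\le s-1).
\]
By induction, $X_j\le C\e^{p-1-j}$ for $j\le s$. Also $\e\|\partial w\|\le C\e^{p-2}$. By Sobolev's inequality and $s\le d/2+1$,
\[
\|w\|_{L^\infty}\le C\e^{-d/2}X_s\le C\e^{p-d-2}\le C\e^3 .
\]
For small $\e$ this improves the assumption $\|w\|_{L^\infty}\le c_0\e^2$, which holds strictly at $t=0$. By continuity we can take $T'=T$, and ii) follows. Point iii) follows from i), ii) and Proposition \ref{avg} with $\vartheta^\e=\theta/\e$. \qed

\section{Proof of Theorem \ref{T2}}\label{s7}

Let $\Psi$ be given by Proposition \ref{approx} with $n=2$. The data of $w=\phi^\e-\app$ belong to $H^1\times L^2$. The nonlinearity in \eqref{nl} is now globally Lipschitz on $L^2$, and it is continuous with linear growth on $H^1$. So the solution exists on $[0,T]$, depends continuously on its data in $H^1\times L^2$, and preserves $H^2\times H^1$ regularity.

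\subsection{A nonlinear modulated stress-energy tensor}

For small $\e$ we have $\partial_\vartheta\Psi\ge c>0$. Therefore the relation
\[
\phi^\e(x)=\Psi(\e,x,\vartheta^\e(x))
\]
defines a function $\vartheta^\e$, whatever the size of $w$. In this section all symbols are evaluated at $\vartheta^\e(x)$. We define
\[
Y=\partial_\vartheta\Psi,\qquad b_\mu=\frac{\D_\mu Y}{Y},\qquad
\xi_\mu=\e\big(\partial_\mu\phi^\e-\D_\mu\Psi\big)=Y\big(\e\partial_\mu\vartheta^\e-K_\mu\big),
\]
and
\[
h_{\mu\nu}=\xi_\mu\xi_\nu-\tfrac12g_{\mu\nu}\xi^\alpha\xi_\alpha .
\]

\begin{prop}\label{scalar}
For $t\in[0,T]$, we have $\|\xi(t)\|\le C(\|\xi(0)\|+\e^2)$.
\end{prop}
\begin{proof}
We can write $\xi=\e\partial w-\big(P(x,\app+w)-P(x,\app)\big)$, where $P$ is smooth with bounded derivatives. So $\xi$ depends continuously in $L^2$ on $(w,\partial_tw)\in H^1\times L^2$. By density we may take the data in $H^2\times H^1$. Then $\xi\in C([0,T];H^1)\cap C^1([0,T];L^2)$, which justifies the computation below.

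For a symbol $a$, the chain rule gives
\[
\partial_\mu\big[a(\e,x,\vartheta^\e)\big]=\D_\mu a+\frac{\xi_\mu}{\e Y}\,\partial_\vartheta a .
\]
Hence
\[
\partial_\mu\xi_\nu=\e\big(\partial_\mu\partial_\nu\phi^\e-\D_\mu\D_\nu\Psi\big)-\xi_\mu b_\nu .
\]
Take the trace, using \eqref{KG}, \eqref{res} and $\phi^\e=\Psi$, and then take the antisymmetric part. We get
\[
\partial^\mu\xi_\mu=-\e^2r-b^\mu\xi_\mu,\qquad \partial_\mu\xi_\nu-\partial_\nu\xi_\mu=b_\mu\xi_\nu-b_\nu\xi_\mu .
\]
Consequently
\[
\partial^\mu h_{\mu\nu}=(\partial^\mu\xi_\mu)\xi_\nu+\xi^\mu(\partial_\mu\xi_\nu-\partial_\nu\xi_\mu)=-\e^2r\,\xi_\nu-b_\nu\,\xi^\alpha\xi_\alpha .
\]
The covector $b$ has size $\e^{-1}$, but $U^\nu b_\nu=O(1)$ by \eqref{key}. Therefore
\[
\Big|\frac d{dt}\int h_{0\nu}U^\nu dx\Big|\le C\|\xi\|^2+C\e^2\|\xi\| .
\]
Since $U$ is uniformly timelike, $h_{0\nu}U^\nu=\frac12|\xi|^2+\xi_0\xi_iU^i$ is comparable to $|\xi|^2$. Gronwall's lemma concludes the proof.
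\end{proof}

\subsection{Conclusion}

Let
\[
\bar\xi=\e\partial\phi^\e-\sqrt{2(V(\phi^\e)+\lambda(k))}\,K/k,
\]
so that $H_0^\e=\frac12\|\bar\xi\|^2$. Write $\Psi_0=\Psi|_{\e=0}$. By \eqref{kink}, $K\partial_\vartheta\Psi_0=\sqrt{2(V(\Psi_0)+\lambda(k))}\,K/k$. The square root is a Lipschitz function of $\Psi_0$, because $\lambda(k)\ge c>0$. Moreover $(\Psi-\Psi_0)/\e$ and $\partial_\mu\Psi$ belong to $\cS_2$. It follows that $\|\xi-\bar\xi\|\le C\e$, and Proposition \ref{scalar} gives i).

For ii), the identity $U\theta=0$ gives
\[
U(\e\phi^\e-\theta)=U^\mu\bar\xi_\mu ,
\]
which tends to zero in $L^\infty([0,T];L^2)$ by i). Integration along the flow of $U$ shows that $\e\phi^\e\to\theta$ in $L^\infty([0,T];L^2_{\rm loc})$. Finally, at each time, $\e\nabla\vartheta^\e-\nabla\theta$ and $\e\partial\phi^\e-K\partial_\vartheta\Psi$ tend to zero in $L^2$, and $\phi^\e=\Psi(\e,x,\vartheta^\e)$. Proposition \ref{avg} gives $\mathbf T^\e(t)\to\mathbf T(t)$. \qed

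\appendix
\section{Unstable wave trains}\label{app}

We include the standard argument that turns a growing mode into a nonlinear instability.

\begin{prop}
Let $\Phi$ be a subluminal profile such that some $L_\eta$ has a negative eigenvalue. Let $\theta$ be a linear, time-independent phase with Gram matrix $G$. There is $c>0$ with the following property. For every $p$ and all small $\e$, there are data within $\e^p$ of $(\Phi(\theta/\e),0)$ in $H^s\times H^{s-1}$ whose solution satisfies $\|\phi^\e(t)-\Phi(\theta/\e)\|_{L^\infty}\ge c$ at some time $t=O(\e|\log\e|)$.
\end{prop}
\begin{proof}
By continuity we may take $\eta$ rational. Then $L$, acting on a finite cover of $\T^N$, has a lowest eigenvalue $-\beta^2<0$ with a real eigenfunction $\psi$. Perturbations that depend only on $\tau=t/\e$ and $\vartheta=\theta/\e$ solve $\partial_\tau^2w+Lw=O(|w|^2)$ on this cover. The linear group is $O(e^{\beta\tau})$ on $H^s\times H^{s-1}$. For the data $\delta(\psi,\beta\psi)$, Duhamel's formula and a continuity argument give
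\[
\|w-\delta e^{\beta\tau}\psi\|_{H^s}\le C\delta^2e^{2\beta\tau}\qquad\text{as long as }\delta e^{\beta\tau}\le c_1,
\]
with $c_1$ small and fixed. So $\|w\|_{L^\infty}\ge c$ at $\tau=\beta^{-1}\log(c_1/\delta)$.

Take $\delta=\e^{p+s+1}$, and multiply these data by a fixed cutoff equal to $1$ on the unit ball. The resulting perturbation has norm at most $\e^p$. By finite speed of propagation, the solution coincides with the periodic one on the ball of radius $\frac12$ up to the time found above. The only alternative is that it ceases to exist earlier, and in that case its deviation has already exceeded $c$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AB} M. J. Ablowitz, D. J. Benney, The evolution of multi-phase modes for nonlinear dispersive waves, \emph{Stud. Appl. Math.} 49 (1970).
\bibitem{BNR} S. Benzoni-Gavage, P. Noble, L. M. Rodrigues, Slow modulations of periodic waves in Hamiltonian PDEs, with application to capillary fluids, \emph{J. Nonlinear Sci.} 24 (2014).
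\bibitem{Br} Y. Brenier, Convergence of the Vlasov--Poisson system to the incompressible Euler equations, \emph{Comm. Partial Differential Equations} 25 (2000).
\bibitem{BKS} T. J. Bridges, A. Kostianko, G. Schneider, A proof of validity for multiphase Whitham modulation theory, \emph{Proc. R. Soc. A} 476 (2020).
\bibitem{BKZ} T. J. Bridges, A. Kostianko, S. Zelik, Validity of the hyperbolic Whitham modulation equations in Sobolev spaces, \emph{J. Differential Equations} 274 (2021).
\bibitem{BM} R. J. Buckingham, P. D. Miller, The sine-Gordon equation in the semiclassical limit: dynamics of fluxon condensates, \emph{Mem. Amer. Math. Soc.} 225 (2013).
\bibitem{DVZ} P. Deift, S. Venakides, X. Zhou, New results in small dispersion KdV by an extension of the steepest descent method for Riemann--Hilbert problems, \emph{Int. Math. Res. Not.} (1997).
\bibitem{dPJM} M. del Pino, R. L. Jerrard, M. Musso, Interface dynamics in semilinear wave equations, \emph{Comm. Math. Phys.} 373 (2020).
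\bibitem{DSSS} A. Doelman, B. Sandstede, A. Scheel, G. Schneider, The dynamics of modulated wave trains, \emph{Mem. Amer. Math. Soc.} 199 (2009).
\bibitem{DS} W.-P. D\"ull, G. Schneider, Validity of Whitham's equations for the modulation of periodic traveling waves in the NLS equation, \emph{J. Nonlinear Sci.} 19 (2009).
\bibitem{EM} W. E, P. Ming, Cauchy--Born rule and the stability of crystalline solids: dynamic problems, \emph{Acta Math. Appl. Sin. Engl. Ser.} 23 (2007).
\bibitem{GH} M. Giaquinta, S. Hildebrandt, \emph{Calculus of Variations I}, Springer, 1996.
\bibitem{Gr} E. Grenier, Semiclassical limit of the nonlinear Schr\"odinger equation in small time, \emph{Proc. Amer. Math. Soc.} 126 (1998).
\bibitem{HKM} T. J. R. Hughes, T. Kato, J. E. Marsden, Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity, \emph{Arch. Rational Mech. Anal.} 63 (1977).
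\bibitem{J} R. L. Jerrard, Defects in semilinear wave equations and timelike minimal surfaces in Minkowski space, \emph{Anal. PDE} 4 (2011).
\bibitem{JKO} V. V. Jikov, S. M. Kozlov, O. A. Oleinik, \emph{Homogenization of Differential Operators and Integral Functionals}, Springer, 1994.
\bibitem{JNRZ} M. A. Johnson, P. Noble, L. M. Rodrigues, K. Zumbrun, Behavior of periodic solutions of viscous conservation laws under localized and nonlocalized perturbations, \emph{Invent. Math.} 197 (2014).
\bibitem{JMMP} C. K. R. T. Jones, R. Marangell, P. D. Miller, R. G. Plaza, On the stability analysis of periodic sine-Gordon traveling waves, \emph{Physica D} 251 (2013).
\bibitem{LL} P. D. Lax, C. D. Levermore, The small dispersion limit of the Korteweg--de Vries equation I--III, \emph{Comm. Pure Appl. Math.} 36 (1983).
\bibitem{Leb} G. Lebeau, Non linear optic and supercritical wave equation, \emph{Bull. Soc. Roy. Sci. Li\`ege} 70 (2001).
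\bibitem{Luke} J. C. Luke, A perturbation method for nonlinear dispersive wave problems, \emph{Proc. Roy. Soc. London A} 292 (1966).
\bibitem{OT} C. Ortner, F. Theil, Justification of the Cauchy--Born approximation of elastodynamics, \emph{Arch. Ration. Mech. Anal.} 207 (2013).
\bibitem{Salvi} T. Salvi, Semi-classical limit of the Klein-Gordon equation to relativistic Euler equations via an adapted modulated energy method, arXiv preprint, July 2024.
\bibitem{W65} G. B. Whitham, Non-linear dispersive waves, \emph{Proc. Roy. Soc. London A} 283 (1965).
\bibitem{W74} G. B. Whitham, \emph{Linear and Nonlinear Waves}, Wiley, 1974.
\end{thebibliography}
\end{document}
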